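\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}
\usepackage{amsmath,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Simultaneous estimation at regression rates: arbitrary classes of rules and the price of the missing responses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Estimating many normal means at once can be viewed as a regression problem whose responses, the means themselves, are never observed. This view accommodates covariates, unequal variances and flexible learning methods, but existing guarantees either concern particular smooth classes of rules or fall well short of regression rates. In this paper we determine what the missing responses cost. We construct a penalized least-squares estimator and show that, for every class of rules and every mean vector, its regret is bounded by the minimax regret of a supervised learner whose responses carry noise of order $\sigma(\log n)^{1/2}\log\log n$. We need no prior, no bound on the means, and no smoothness of the rules. We then prove that this noise level cannot be lowered by any estimator: the optimal regret against the best of $M$ rules has exact order $\sigma^2\delta\log(1/\delta)\{\log\log(1/\delta)\}^2$ for small $\delta=(\log M)/n$. Finally, we characterize the optimal regret against $M$ rules in every dominated model with a bounded estimand, through a Hellinger modulus of a single observation.
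\end{abstract}

\section{Introduction}
\label{section-intro}

We study how to estimate $\theta=(\theta_1,\dots,\theta_n)^\top$ from independent observations $X_i\sim N(\theta_i,\sigma_i^2)$ with known variances. The $\theta_i$ may be treatment effects in parallel experiments, expression levels of genes, or intensities of pixels. In most applications each $X_i$ comes with further information, such as its standard error, covariates, or its spatial neighbors.

The compound decision formulation of \citet{Robbins1951} treats $\theta$ as fixed and compares an estimator with the best member of a class of rules. The excess risk is called the regret. When $\sigma_i=\sigma$ and there is no further information, the usual class consists of all rules of the form $d(X_i)$, and the best one is
\begin{equation}
\label{oracle}
d^*(x)=\frac{\sum_{i}\theta_i\,\phi\{(x-\theta_i)/\sigma\}}{\sum_{i}\phi\{(x-\theta_i)/\sigma\}},
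\end{equation}
where $\phi$ is the standard normal density. Empirical Bayes methods imitate $d^*$ very well \citep{JiangZhang2009,IgnatiadisKankanala2026}. If the means are drawn from a compactly supported prior, the minimax regret is now known to have order $n^{-1}(\log n/\log\log n)^2$ \citep{PolyanskiyWu2021,ChenWu2026}, and constrained nonparametric maximum likelihood attains it \citep{HundrieserManole2026}. Extensions to unequal variances \citep{Jiang2020,Soloff2025} and to covariates \citep{IgnatiadisWager2019} obtain fast rates by modeling how the means relate to this information.

A different route starts from a remark of \citet{Stigler1990}: if we could see the pairs $(X_i,\theta_i)$, finding a good rule would be ordinary regression. \citet{BarbehennZhao2022} turned this into a nonparametric method by minimizing the unbiased risk estimate (SURE) of \citet{Stein1981}; see also \citet{Zhao2021}. Up to logarithms, they obtained regret $n^{-1/2}$ for monotone rules whose derivatives have bounded variation, and $n^{-1/3}$ under monotonicity alone. They also suggested that the approach should extend to covariates, dependence structures and deep networks. \citet{Ghosh2025} showed that minimizing SURE over posterior means gives regret $n^{-1}\log^4 n$ when the variances are equal and the means come from a compactly supported prior. They proved fast rates under misspecification as well, for rules that are affine in $X_i$. Self-supervised image denoising rests on the same idea \citep{TachellaDavies2026}.

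Two questions remain open. The first is whether the analogy with regression holds for a general class of rules. A supervised learner needs only a bound on the size of its class. SURE also needs control of derivatives, without which it overfits, and the available bounds for general classes use uniform convergence and so do not go below $n^{-1/2}$. The second question is whether the missing responses have an unavoidable cost, and how large it is.

In this paper we answer both questions. First, we replace the derivative in SURE by a specially designed finite difference. Theorem~\ref{thrm-main} shows that the resulting estimator competes with any class of rules, for every $\theta\in\mathbb R^n$, as well as the best supervised learner could if its noise variance were inflated by a factor of order $\log n(\log\log n)^2$. This gives fast rates for trees, neural networks and spatial denoisers with no assumption on the means, and it improves the rate for monotone rules from $n^{-1/3}$ to $n^{-2/3}$, up to logarithms. Second, Theorem~\ref{thrm-price} shows that no estimator can reduce the inflation factor, iterated logarithm included. Finally, Theorem~\ref{thrm-general} identifies the corresponding price for finite classes in an arbitrary noise model. All proofs are in the Appendix.

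\section{A Penalized Regression Framework Without Derivatives}
\label{section-framework}

Write $X_i=\theta_i+\sigma_iZ_i$, where the $Z_i$ are independent $N(0,1)$ variables and the constants $0<\sigma_i\le\sigma$ are known. Each index has side information $S_i$ in a measurable space $\mathcal S$. One component of $S_i$ is $\sigma_i$, and we write $\sigma(s)\in(0,\sigma]$ for this component of $s\in\mathcal S$. A \emph{rule} is any measurable function $d:\mathbb R\times\mathcal S\to\mathbb R$. Its loss and risk are
\begin{equation}
\label{loss}
R_n(d)=\frac1n\sum_{i=1}^n\{\theta_i-d(X_i,S_i)\}^2,\qquad R(d;\theta)=E\,R_n(d).
\end{equation}
For a fitted rule, $R(\hat d;\theta)=E\,R_n(\hat d)$ is evaluated on the data used to fit it. Throughout, $c$ and $C$ denote positive universal constants that may change from line to line.

The side information may itself involve the data. We assume only that the indices can be split into $k$ blocks such that $S_i$ is a function of the observations outside the block containing $i$. Fixed covariates correspond to $k=1$. Vector means with $p$ coordinates and independent errors correspond to $k=p$. A denoiser that looks at a $(2r+1)\times(2r+1)$ window around each pixel corresponds to $k=(r+1)^2$. Such blocks are a familiar device in universal denoising \citep{Weissman2005}.

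To estimate the risk we must estimate terms of the form $E\{Zu(Z)\}$, where $Z\sim N(0,1)$. Stein's lemma rewrites these as $E\{u'(Z)\}$, which requires $u$ to be smooth. However, $E\{Zu(Z)\}$ is also the derivative at zero of $v\mapsto E\{u(Z+v)\}$, and this function is analytic for every bounded $u$. We therefore differentiate it numerically.

Fix $T\ge2$, and let
\[
q=\lceil 2T^2\rceil,\qquad \Omega=T\Big(1+6\sum_{l=1}^q\frac1l\Big),\qquad W(v)=\prod_{l=1}^q\frac{\sin(6Tv/l)}{6Tv/l}.
\]
Note that $\Omega\asymp T\log T$. For $j\in\mathbb Z$, define nodes and weights by
\begin{equation}
\label{weights}
v_j=\frac{(2j+1)\pi}{2\Omega},\qquad p_j=\frac{4}{\pi^2(2j+1)^2},\qquad a_j=(-1)^j\,\Omega\,p_j\,W(v_j)\,1(|v_j|\le T).
\end{equation}
Only $\mathcal O(T^2\log T)$ of the $a_j$ are nonzero. Lemma~\ref{lemma-difference} shows that these weights are sharply localized and still reproduce Stein's identity almost exactly.

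\begin{lemma}
\label{lemma-difference}
The weights \eqref{weights} have the following properties.
\begin{enumerate}
\item $\sum_j|a_j|\le\Omega$ and $\sum_j|a_j|\exp(2T|v_j|)\le e\,\Omega$.
\item For every measurable $u:\mathbb R\to[-1,1]$,
\[
\Big|E\{Zu(Z)\}-\sum_j a_jE\{u(Z+v_j)\}\Big|\le CT\Omega\,e^{-T^2/2}.
\]
\end{enumerate}
\end{lemma}

Our risk estimate is the penalized least-squares criterion
\begin{equation}
\label{risk-estimate}
\hat R_T(d)=\frac1n\sum_{i=1}^n\Big[\{X_i-d(X_i,S_i)\}^2+2\sigma_i\sum_ja_j\,d(X_i+\sigma_iv_j,S_i)-\sigma_i^2\Big].
\end{equation}
It uses only values of $d$, so it applies to discontinuous rules and to rules available only as computer programs.

Smoothing Stein's identity is not a new idea. \citet{BarbehennZhao2022} used a Gaussian kernel, whose bias limits their rate. \citet{Zhang1997} used the sinc kernel to estimate $d^*$, and \citet{ChenLei2025} used it to evaluate threshold rules in selection problems. The sinc kernel has very small bias, but its tails are long. What \eqref{weights} adds is the exponential bound in part 1 of Lemma~\ref{lemma-difference}. Because of it, the fluctuations of the penalty are controlled by the squared error of the rule at the observations, which is what fast rates require. The weights combine the differentiation formula of \citet{Riesz1914} with a window of the type introduced by \citet{Ingham1934}.

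\section{Regression over Arbitrary Classes of Rules}
\label{section-main}

Let $\mathcal D$ be a class of rules. An estimate far from $X_i$ is almost never useful, so for each $d\in\mathcal D$ we let $d_T(x,s)$ be the projection of $d(x,s)$ onto $[x-T\sigma(s),\,x+T\sigma(s)]$, and we write $\mathcal D_T=\{d_T:d\in\mathcal D\}$. We propose the estimator
\begin{equation}
\label{estimator}
\hat g=\arg\min_{d\in\mathcal D_T}\hat R_T(d),\qquad
\hat f=\arg\min_{d\in\mathcal D_T}\hat R_T\Big(\frac{d+\hat g}{2}\Big),\qquad
\hat d=\frac34\hat g+\frac14\hat f.
\end{equation}
The second step is a variant of the star algorithm of \citet{Audibert2007}. If $\mathcal D_T$ is convex we may take $\hat f=\hat g$, and then $\hat d$ simply minimizes \eqref{risk-estimate}. To ensure measurability, we assume that every member of $\mathcal D$ is a pointwise limit of members of one countable subclass. If the minima are not attained, minimizers up to a tolerance $\sigma^2e^{-T^2/4}$ may be used.

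We next describe the supervised problem that serves as our benchmark. Let $\mathcal Z\subset\mathbb R\times\mathcal S$ be any set that contains every possible value of $(x,S_i)$ with $|x-\theta_i|\le2T\sigma_i$, for all $i$. This set is used only in the analysis, and $\mathcal Z=\mathbb R\times\mathcal S$ is always allowed. A supervised learner is given points $z_l=(x_l,s_l)\in\mathcal Z$, $l=1,\dots,m$. It predicts each response $y_l$ by some $\hat y_l$ after seeing \emph{all of the other responses}. Its minimax total regret is
\begin{equation}
\label{supervised}
\mathcal V_n(B)=\sup_{\substack{0\le m\le n\\ z_1,\dots,z_m\in\mathcal Z}}\ \inf_{\hat y}\ \sup_{y:\,\max_l|y_l-x_l|\le B}\Big[\sum_{l=1}^m(y_l-\hat y_l)^2-\inf_{d\in\mathcal D_T}\sum_{l=1}^m\{y_l-d(z_l)\}^2\Big].
\end{equation}
Any guarantee for leave-one-out or online regression with arbitrary bounded responses is an upper bound on $\mathcal V_n$. We also use the offset Rademacher complexity \citep{Liang2015}
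\begin{equation}
\label{offset}
\mathcal R_n(A)=\sup_{\substack{0\le m\le n\\ z_1,\dots,z_m\in\mathcal Z}}\ \sup_{d_0\in\mathcal D_T}\ E\sup_{u\in\mathcal D_T-d_0}\sum_{l=1}^m\big\{2A\epsilon_lu(z_l)-u(z_l)^2\big\},
\end{equation}
where the $\epsilon_l$ are independent random signs. Theorem~\ref{thrm-main} is our main result.

\begin{theorem}
\label{thrm-main}
For every class $\mathcal D$, every $T\ge2$ and every $\theta\in\mathbb R^n$, the estimator \eqref{estimator} satisfies
\[
R(\hat d;\theta)-\inf_{d\in\mathcal D}R(d;\theta)\le\frac{k}{20n}\,\mathcal R_n(120\,\sigma\Omega)+C\sigma^2e^{-T^2/4}.
\]
Moreover, $\mathcal R_n(A)\le\mathcal V_n(A+T\sigma)$ for all $A>0$, and hence
\[
R(\hat d;\theta)-\inf_{d\in\mathcal D}R(d;\theta)\le\frac{k}{20n}\,\mathcal V_n(121\,\sigma\Omega)+C\sigma^2e^{-T^2/4}.
\]
\end{theorem}

For the rest of this section we take $n\ge3$ and $T=2(\log n)^{1/2}$. The last term is then $C\sigma^2/n$, and $\Omega^2$ has the order of
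\[
\Lambda_n=\log n\,(\log\log n)^2 .
\]
Theorem~\ref{thrm-main} thus makes Stigler's analogy precise. Whatever regret a supervised learner can guarantee against noise of order $\sigma\Lambda_n^{1/2}$ can be achieved without seeing any $\theta_i$. The oracle risk has leading constant one, and the class need not contain, or approximate, any Bayes rule.

The true responses $\theta_i$ already lie up to about $T\sigma$ from the $X_i$, so it is also natural to compare with $\mathcal V_n(2T\sigma)$. For convex $\mathcal D_T$, rescaling $u$ in \eqref{offset} gives $\mathcal R_n(A)\le(A/A_0)^2\,\mathcal R_n(A_0)$ when $A\ge A_0$. Taking $A_0=T\sigma$ shows that the regret is at most $Ck(\log\log n)^2\,\mathcal V_n(2T\sigma)/n+C\sigma^2/n$.

In the proof we regard the penalty as a single evaluation of the rule at a randomly shifted point. Lemma~\ref{lemma-difference} implies that the law of this point is dominated by a constant multiple of the law of $X_i$, apart from a rare event. Symmetrization with an offset, as in \citet{Liang2015}, then applies. The inequality between $\mathcal R_n$ and $\mathcal V_n$ adapts an argument of \citet{RakhlinSridharan2014}. \citet{Jana2023} used offset complexities for monotone rules in the Poisson model, where an exact difference formula is available.

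Corollary~\ref{cor-entropy} translates the theorem into familiar rates. Let $\mathcal N(t)$ be the largest $t$-covering number of $\mathcal D_T$ in the seminorm $\{n^{-1}\sum_{l\le m}d(z_l)^2\}^{1/2}$, over $m\le n$ and $z_l\in\mathcal Z$. Projection cannot increase covering numbers.

\begin{corollary}
\label{cor-entropy}
The regret $R(\hat d;\theta)-\inf_{d\in\mathcal D}R(d;\theta)$ is at most
\begin{enumerate}
\item $Ck\sigma^2\Lambda_nD(\log n)/n$ for all $\theta\in\mathbb R^n$, if $\mathcal D$ has pseudo-dimension at most $D$, where $D\ge1$;
\item $C_p\,k\,(\sigma^2\Lambda_nB^p/n)^{2/(2+p)}+C\sigma^2/n$, if $\log\mathcal N(t)\le(B/t)^p$ for all $t>0$, where $0<p<2$ and $C_p$ depends only on $p$.
\end{enumerate}
\end{corollary}

Part 1 covers regression trees, thresholding rules and neural networks. For example, ReLU networks with $w$ weights and $L$ layers have $D=\mathcal O(wL\log w)$ \citep{Bartlett2019}, with no restriction on the size of the weights. The bound scales with $\sigma^2$, so it does not deteriorate when the noise is low. Corollary~\ref{cor-classes} treats two classes from earlier work.

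\begin{corollary}
\label{cor-classes}
Suppose that $S_i=\sigma_i$ and $\max_i|\theta_i|\le\mu$, where $\mu>0$.
\begin{enumerate}
\item Let $\sigma_i=\sigma$ and let $\mathcal D$ consist of all non-decreasing functions of $x$. Then
\[
R(\hat d;\theta)-R(d^*;\theta)\le C\sigma^2\Big[\frac{\Lambda_n\{\mu/\sigma+(\log n)^{1/2}\}}{n}\Big]^{2/3}.
\]
\item Let $\sigma_0\le\sigma_i\le\sigma$ with $\sigma_0>0$, and let $\mathcal D$ consist of the posterior means $d_G(x,\sigma_i)$ of all priors $G$ on $[-\mu,\mu]$. Then, for a constant $C'$ depending only on $\mu$, $\sigma_0$ and $\sigma$,
\[
R(\hat d;\theta)-\inf_GR(d_G;\theta)\le C'\,\frac{(\log n)^3(\log\log n)^2}{n}.
\]
\end{enumerate}
\end{corollary}

The estimator in part 1 solves a convex quadratic program and does not need to know $\mu$. Its regret is $o(\sigma^2)$ whenever $\mu/\sigma=o(n/\Lambda_n)$, while the bounds of \citet{BarbehennZhao2022} require $\mu=o(n^{1/4})$ at best. Part 2 holds for fixed means that may be related to the variances in any way. This is the misspecified case, for which \citet{Ghosh2025} give uniform convergence bounds.

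\section{The Price of the Missing Responses}
\label{section-price}

It is natural to suspect that the factor $\Lambda_n$, and especially its iterated logarithm, reflects our choice of weights. It does not. Suppose that $\sigma_i=\sigma$ and that the side information is non-random, and define the optimal regret against $M$ rules by
\begin{equation}
\label{minimax}
\Psi(n,M)=\sup_{\substack{S_1,\dots,S_n\\|\mathcal D|\le M}}\ \inf_{\hat\theta}\ \sup_{\theta\in\mathbb R^n}\Big[\frac1n\sum_{i=1}^nE(\theta_i-\hat\theta_i)^2-\min_{d\in\mathcal D}R(d;\theta)\Big].
\end{equation}
The infimum is over all estimators, which may be tailored to $\mathcal D$. Theorem~\ref{thrm-price} determines $\Psi$ up to universal constants.

\begin{theorem}
\label{thrm-price}
Let $n\ge1$, $M\ge2$, $\delta=\min\{1,(\log M)/n\}$ and $\ell=e+\log(1/\delta)$. Then
\[
c\,\sigma^2\delta\,\ell(\log\ell)^2\le\Psi(n,M)\le C\,\sigma^2\delta\,\ell(\log\ell)^2 .
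\]
If $\log M\le n$, the upper bound is attained by \eqref{estimator} with $T=2\ell^{1/2}$. If $M=2$, the lower bound holds without side information.
\end{theorem}

The optimal rate of aggregation in ordinary regression is $\sigma^2\delta$ \citep{Tsybakov2003}, so the price of the missing responses is exactly of order $\ell(\log\ell)^2$. Even competing with two given rules can cost $\sigma^2\Lambda_n/n$.

It follows that the noise level in Theorem~\ref{thrm-main} has the smallest possible order. For $M$ rules and $B\ge T\sigma$, exponential weighting gives $\mathcal V_n(B)\le8B^2\log M$ \citep[Chapter~3]{CesaBianchiLugosi2006}. A version of Theorem~\ref{thrm-main} with $T=2(\log n)^{1/2}$ and $B=o(\sigma\Lambda_n^{1/2})$, for any estimator, would therefore contradict Theorem~\ref{thrm-price}.

For the lower bound we place the means in two clusters, separated by a distance of order $\sigma\ell^{1/2}$. The marginal density then has a sharp valley between the clusters. A small perturbation can oscillate in this valley at a frequency of order $\ell^{1/2}\log\ell$, which changes the best rule a great deal and the distribution of the data very little. The same mechanism produces the logarithm in Markov--Bernstein inequalities for the weight $e^{-|x|}$ \citep{NevaiTotik1986}. \citet{ChenWu2026} used inequalities of this kind to bound regret by squared Hellinger distance. Their upper bound for sub-Gaussian priors contains a factor of the form $\ell(\log\ell)^2$, and they show that it is optimal up to the iterated logarithms.

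\section{Removing the Gaussian Assumption}
\label{section-general}

We now ask what determines the price in other models. Let $X_i\sim P_{\theta_i}$ be independent, where $\{P_\theta:\theta\in\Theta\}$ is any family dominated by a $\sigma$-finite measure, and let the estimands be $\tau(\theta_i)\in[-1,1]$. This allows counts, non-Gaussian errors and nuisance parameters such as unknown variances. Define $\Psi(n,M)$ as in \eqref{minimax}, with $\tau(\theta_i)$ as the target and the inner supremum over $\Theta^n$.

For two priors $G^+$ and $G^-$ on $\Theta$, let $f^\pm$ be the marginal densities of one observation and $d^\pm$ the posterior means of $\tau$. Put
\[
H^2=1-\int(f^+f^-)^{1/2},\qquad\Delta=\int(d^+-d^-)^2\min(f^+,f^-).
\]
The first quantity measures how easily the priors can be told apart, and the second measures the cost of confusing them. Define the modulus
\[
\omega(\delta)=\sup\{E\Delta:EH^2\le\delta\},
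\]
where the supremum is over random pairs of finitely supported priors that take finitely many values. Mixing such pairs shows that $\omega$ is concave, and it is clearly non-decreasing. Theorem~\ref{thrm-general} shows that this modulus governs the compound problem.

\begin{theorem}
\label{thrm-general}
For every such model, $n\ge1$ and $M\ge2$, with $\delta=\min\{1,(\log M)/n\}$,
\[
\frac{\omega(\delta)}{256}\le\Psi(n,M)\le2\,\omega(\delta)+48\,\delta .
\]
The upper bound is attained by an estimator whose $i$th component depends on the observations only through $X_1,\dots,X_i$.
\end{theorem}

Concavity gives $\omega(\delta)\ge\delta\,\omega(1)$, and $\omega(1)>0$ as soon as two parameter values with different estimands have laws that are not mutually singular. In every such model, therefore, $\Psi(n,M)\asymp\omega(\delta)$ uniformly in $n$ and $M$, with an upper constant that depends only on $\omega(1)$. In particular, having to estimate sequentially does not change the rate.

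As an example, take $P_\theta=N(\theta,1)$ with $\Theta=[-1,1]$. Theorem 1 of \citet{ChenWu2026} bounds $\int(d^+-d^-)^2f^+$ by a constant times $H^2\log(1/H)/\log\log(1/H)$ for small $H$. Theorem~\ref{thrm-general} then gives $\Psi(n,M)\le C\delta\ell/\log\ell$. The larger price in Theorem~\ref{thrm-price} is thus caused by widely separated means.

Theorem~\ref{thrm-general} is a compound analogue of the theory of \citet{DonohoLiu1991} for linear functionals. For the upper bound we combine the minimax theorem with the chain rule for mutual information. This method is due to \citet{RussoVanRoy2016} and \citet{LattimoreSzepesvari2019}; see also \citet{Foster2022}, and \citet{NoWeissman2014} for filtering. Here it yields a bound that is tight in both $n$ and $M$. Unlike Theorem~\ref{thrm-main}, it does not give an explicit estimator.

\section{Discussion}
\label{section-disc}

The regression view of simultaneous estimation suggests that any regression method could be used to estimate normal means. We have shown that this is correct, once the derivative in SURE is replaced by a suitable difference, and we have found the exact order of the loss in efficiency. For finite classes we have also found the corresponding loss in general noise models.

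Our results have several limitations. The constants are crude, and we have not examined the estimator numerically. For non-convex classes, \eqref{estimator} requires global optimization, as supervised least squares does. The factor $\Lambda_n$ is sharp in the worst case over classes, but special structure can help: in the classical problem with bounded means, the methods cited in Section~\ref{section-intro} have smaller logarithmic factors than Corollary~\ref{cor-classes}. Finally, we do not know whether the dependence on $k$ is optimal, or whether the comparison with supervised learning extends to every class in every noise model.

\appendix

\section{Proofs}

\subsection{Proof of Lemma \ref{lemma-difference}}

We have $\sum_jp_j=1$ and $|W|\le1$, so $\sum_j|a_j|\le\Omega$. Let $l_0=\min(\lfloor2T|v|\rfloor,q)$. Each of the first $l_0$ factors of $W(v)$ has absolute value at most $l_0/(6T|v|)\le1/3$. Hence
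\begin{equation}
\label{window}
|W(v)|\le e^{-l_0}\le\exp\{1-2T\min(|v|,T)\},
\end{equation}
which completes part 1.

For part 2, the difference equals $-\int uh$, where $h(z)=\sum_ja_j\phi(z-v_j)-z\phi(z)$. It suffices to bound $\int|h|$. The Fourier transform of $h$ is
\[
\int e^{\mathrm i\lambda z}h(z)\,dz=e^{-\lambda^2/2}\Big(\sum_ja_je^{\mathrm i\lambda v_j}-\mathrm i\lambda\Big).
\]
Pairing the terms $j$ and $-j-1$ gives
\[
\Omega\sum_j(-1)^jp_je^{\mathrm i\lambda v_j}=\mathrm i\,\frac{8\Omega}{\pi^2}\sum_{j\ge0}\frac{(-1)^j}{(2j+1)^2}\sin\frac{(2j+1)\pi\lambda}{2\Omega}=\mathrm i\,\mathrm{tri}(\lambda).
\]
This is the Fourier series of the triangle wave of period $4\Omega$, which satisfies $|\mathrm{tri}|\le\Omega$ and $\mathrm{tri}(\lambda)=\lambda$ for $|\lambda|\le\Omega$.

Now $W(v)=Ee^{\mathrm ivY}$, where $Y$ is a sum of independent variables that are uniform on $[-6T/l,6T/l]$, $l=1,\dots,q$. Thus $EY=0$ and $|Y|\le\Omega-T$, and
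\[
\Omega\sum_j(-1)^jp_jW(v_j)e^{\mathrm i\lambda v_j}=\mathrm i\,E\,\mathrm{tri}(\lambda+Y).
\]
The right side equals $\mathrm i\lambda$ for $|\lambda|\le T$, and it always has modulus at most $\Omega$. By \eqref{window}, removing the terms with $|v_j|>T$ changes it by at most $\Omega e^{1-2T^2}$. Fourier inversion gives
\[
\sup_z|h(z)|\le\frac1{2\pi}\int_{|\lambda|>T}(\Omega+|\lambda|)e^{-\lambda^2/2}d\lambda+\Omega e^{1-2T^2}\le C\Omega e^{-T^2/2}.
\]
We use this bound on $|z|\le2T$. On the complement,
\[
\int_{|z|>2T}|h|\le\Omega\,P(|Z|>T)+E\{|Z|1(|Z|>2T)\}\le C\Omega e^{-T^2/2}.
\]
Adding the two contributions proves part 2. \qed

\subsection{Proof of Theorem \ref{thrm-main}}

Write $\eta=C\sigma^2e^{-T^2/4}$ with $C$ sufficiently large. It absorbs any fixed polynomial in $T$ multiplied by $\sigma^2e^{-T^2/2}$.

\medskip\noindent\emph{Step 1: projection.}
If $|Z_i|\le T$, then $\theta_i$ lies in the interval onto which we project, so projection cannot increase the error. Otherwise $|\theta_i-d_T(X_i,S_i)|\le2\sigma|Z_i|$. Hence $R(d_T;\theta)\le R(d;\theta)+\eta$, and it suffices to compare $\hat d$ with a fixed $d_0\in\mathcal D_T$. Let $\mathcal U=\mathcal D_T-d_0$. Every $u\in\mathcal U$ satisfies $|u|\le2T\sigma$.

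\medskip\noindent\emph{Step 2: a basic inequality.}
Let $\|u\|^2=n^{-1}\sum_iu(X_i,S_i)^2$. Since $\hat R_T(d)$ equals $\|d\|^2$ plus an affine functional of $d$,
\[
\hat R_T\{(f+g)/2\}=\tfrac12\hat R_T(f)+\tfrac12\hat R_T(g)-\tfrac14\|f-g\|^2 .
\]
Put $\alpha=\|\hat g-d_0\|$, $\beta=\|\hat f-\hat g\|$ and $\bar g=(\hat f+\hat g)/2$. By \eqref{estimator}, $\hat R_T(\hat g)\le\hat R_T(d_0)$ and
\[
\hat R_T(\bar g)\le\hat R_T\{(d_0+\hat g)/2\}\le\hat R_T(d_0)-\alpha^2/4 .
\]
Since $\hat d=(\bar g+\hat g)/2$, it follows that
\begin{align*}
\hat R_T(d_0)-\hat R_T(\hat d)&\ge\frac{\alpha^2}8+\frac{\beta^2}{16}\ge\frac1{10}\Big\{\frac34\alpha^2+\frac14(\alpha+\beta)^2\Big\}\\
&\ge\frac1{10}\Big\{\frac34\|\hat g-d_0\|^2+\frac14\|\hat f-d_0\|^2\Big\}.
\end{align*}
With approximate minimizers, these inequalities lose at most twice the tolerance. Next, write $u_i(z)=u(\theta_i+\sigma_iz,S_i)$ and define the linear functionals
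\[
\xi_i(u)=\sigma_i\Big\{Z_iu_i(Z_i)-\sum_ja_ju_i(Z_i+v_j)\Big\}.
\]
Expanding the squares shows that $R_n(d)-\hat R_T(d)$ equals $2n^{-1}\sum_i\xi_i(d)$ plus a term that does not depend on $d$. Because $\hat d-d_0=\frac34(\hat g-d_0)+\frac14(\hat f-d_0)$, we obtain
\begin{equation}
\label{basic}
n\{R_n(\hat d)-R_n(d_0)\}\le\sup_{u\in\mathcal U}\sum_{i=1}^n\Big\{2\xi_i(u)-\frac1{10}u_i(Z_i)^2\Big\}.
\end{equation}

\medskip\noindent\emph{Step 3: random shifts.}
The right side of \eqref{basic} is at most the sum of the corresponding suprema over the $k$ blocks. Fix a block $I$ and condition on the observations outside it. The functions $u_i$, $i\in I$, are then non-random. In Steps 3 and 4, sums over $i$ are over $I$ and expectations are conditional.

Let $(V_i,\kappa_i)$ be independent pairs, independent of the data. Each equals $(v_j,\operatorname{sign}a_j)$ with probability $|a_j|/\Omega$, and $(0,0)$ with the remaining probability. Define
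\[
F_i(u)=2\sigma_iZ_iu_i(Z_i)-2\sigma_i\Omega\kappa_iu_i(Z_i+V_i)-\tfrac1{10}u_i(Z_i)^2 .
\]
Averaging $F_i(u)$ over $(V_i,\kappa_i)$ gives the summand in \eqref{basic}. By Jensen's inequality, it suffices to bound $E\sup_u\sum_iF_i(u)$.

Let $\chi_i=1(|Z_i|\le T)$ and $\tilde\chi_i=\chi_i|\kappa_i|$. Since $|F_i(u)|\le C\sigma^2T(|Z_i|+\Omega)$, we have $E\sup_u(1-\chi_i)|F_i(u)|\le\eta$. Together with part 2 of Lemma~\ref{lemma-difference}, this gives
\begin{equation}
\label{drift}
E\{\chi_iF_i(u)\}\le2\eta-\tfrac1{10}E\{u_i(Z_i)^2\}.
\end{equation}
If $\tilde\chi_i=1$ then $|Z_i+V_i|\le2T$, and for $|z|\le2T$ we have $\phi(z-v)\le\phi(z)e^{2T|v|}$. By part 1 of Lemma~\ref{lemma-difference},
\begin{equation}
\label{domination}
E\{\tilde\chi_iu_i(Z_i+V_i)^2\}\le\sum_j\frac{|a_j|}\Omega\int_{|z|\le2T}u_i(z)^2\phi(z-v_j)\,dz\le e\,E\{u_i(Z_i)^2\}.
\end{equation}

\medskip\noindent\emph{Step 4: symmetrization and contraction.}
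Define
\[
Q_i(u)=\tfrac1{80}\big\{\chi_iu_i(Z_i)^2+\tilde\chi_iu_i(Z_i+V_i)^2\big\},\qquad Y_i(u)=\chi_iF_i(u)+Q_i(u).
\]
Since $2(1+e)/80<1/10$, inequalities \eqref{drift} and \eqref{domination} give $EY_i(u)+EQ_i(u)\le2\eta$. Therefore
\[
\chi_iF_i(u)\le Y_i(u)-EY_i(u)-Q_i(u)-EQ_i(u)+2\eta .
\]
Let $(Y_i',Q_i')$ be computed from an independent copy of $(Z_i,V_i,\kappa_i)$. Exchanging the two copies reverses the sign of $Y_i-Y_i'$ and leaves $Q_i+Q_i'$ unchanged. Hence
\begin{align}
E\sup_u\sum_iF_i(u)&\le E\sup_u\sum_i\big[\epsilon_i\{Y_i(u)-Y_i'(u)\}-Q_i(u)-Q_i'(u)\big]+3|I|\eta\nonumber\\
&\le2E\sup_u\sum_i\{\epsilon_iY_i(u)-Q_i(u)\}+3|I|\eta .\label{symmetrized}
\end{align}

We use the following contraction inequality \citep{MeirZhang2003}. If each $\psi_i$ is $L$-Lipschitz and $\Phi$ is any bounded function on a bounded set of vectors $t$, then
\[
E\sup_t\Big\{\sum_i\epsilon_i\psi_i(t_i)+\Phi(t)\Big\}\le E\sup_t\Big\{L\sum_i\epsilon_it_i+\Phi(t)\Big\}.
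\]
It is proved one coordinate at a time. After the other terms are absorbed into $\Phi$, the average over $\epsilon_i$ is $\frac12\sup_{t,t'}\{\psi_i(t_i)-\psi_i(t_i')+\Phi(t)+\Phi(t')\}$. We bound the difference by $L|t_i-t_i'|$, and symmetry in $t,t'$ removes the absolute value.

We can write $Y_i(u)=\chi_i\psi_i\{u_i(Z_i)\}+\tilde\chi_i\tilde\psi_i\{u_i(Z_i+V_i)\}$, where
\[
\psi_i(t)=2\sigma_iZ_it-\tfrac7{80}t^2,\qquad\tilde\psi_i(t)=-2\sigma_i\Omega\kappa_it+\tfrac1{80}t^2 .
\]
When $\chi_i=1$, both functions are $3\sigma\Omega$-Lipschitz on $|t|\le2T\sigma$. Split the last supremum in \eqref{symmetrized} into one for the unshifted points and one for the shifted points, and condition on everything except the signs. The points $(X_i,S_i)$ with $\chi_i=1$ and $(X_i+\sigma_iV_i,S_i)$ with $\tilde\chi_i=1$ all lie in $\mathcal Z$. By contraction, each of the two expected suprema is at most an expression of the form
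\[
E\sup_{u\in\mathcal U}\sum_l\big\{3\sigma\Omega\,\epsilon_lu(z_l)-\tfrac1{80}u(z_l)^2\big\}\le\tfrac1{80}\mathcal R_n(120\,\sigma\Omega).
\]
The block thus contributes at most $\mathcal R_n(120\,\sigma\Omega)/20+3|I|\eta$. Summing over blocks and using \eqref{basic} proves the first assertion.

\medskip\noindent\emph{Step 5: comparison with supervised learning.}
Fix $z_1,\dots,z_m$ and $d_0\in\mathcal D_T$, and let $y_l=d_0(z_l)+A\epsilon_l$. Then $|y_l-x_l|\le A+T\sigma$. Any prediction $\hat y_l$ is independent of $\epsilon_l$, so $E(y_l-\hat y_l)^2\ge A^2$. On the other hand,
\[
\inf_{d\in\mathcal D_T}\sum_l\{y_l-d(z_l)\}^2=mA^2-\sup_{u\in\mathcal D_T-d_0}\sum_l\{2A\epsilon_lu(z_l)-u(z_l)^2\}.
\]
The expected regret of every learner is therefore at least the expectation in \eqref{offset}. This proves $\mathcal R_n(A)\le\mathcal V_n(A+T\sigma)$. The last assertion follows because $T\le\Omega$ and $\mathcal V_n$ is non-decreasing. \qed

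\subsection{Proofs of Corollaries \ref{cor-entropy} and \ref{cor-classes}}

We first record two standard bounds. For a fixed vector $t$ and $\rho>0$,
\[
E\exp\Big[\frac{\rho}{2A^2}\sum_l(2A\epsilon_lt_l-\rho t_l^2)\Big]\le1 .
\]
For any set of $M$ vectors, Jensen's inequality then gives
\begin{equation}
\label{finite}
E\max_t\sum_l(2A\epsilon_lt_l-\rho t_l^2)\le\frac{2A^2\log M}{\rho}.
\end{equation}
Next, let $\pi u$ be a nearest point to $u$ in a $\gamma$-cover of $\mathcal D_T-d_0$, and use $-\|u\|^2\le\gamma^2-\|\pi u\|^2/2$ in the covering seminorm. Apply \eqref{finite} with $\rho=1/2$ to the vectors $\pi u$. Apply Dudley's entropy bound to the vectors $u-\pi u$, whose covering numbers are at most $\mathcal N(t)^2$ for $t\le\gamma$. For $0\le\alpha\le\gamma$, this gives
\begin{equation}
\label{chaining}
\frac{\mathcal R_n(A)}n\le\gamma^2+\frac{4A^2\log\mathcal N(\gamma)}n+CA\Big[\alpha+n^{-1/2}\int_\alpha^\gamma\{\log\mathcal N(t)\}^{1/2}dt\Big].
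\end{equation}
We use \eqref{chaining} in Theorem~\ref{thrm-main} with $A=120\,\sigma\Omega\le C\sigma\Lambda_n^{1/2}$.

\begin{proof}[Proof of Corollary \ref{cor-entropy}]
For part 1, take $\mathcal Z=\mathbb R\times\mathcal S$. At each point, $d_T(x,s)-x$ is a continuous non-decreasing function of $d(x,s)$. The class of these functions therefore has pseudo-dimension at most $D$, and it is bounded by $T\sigma$. By \citet{Haussler1995}, $\log\mathcal N(t)\le CD\log(CT\sigma/t)$ for $t\le T\sigma$. Take $\alpha=\gamma=\sigma/n$ in \eqref{chaining}.

For part 2, take $\alpha=0$ and $\gamma=(A^2B^p/n)^{1/(2+p)}$. Every term of \eqref{chaining} is then at most $C_p\gamma^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-classes}]
Here $k=1$, and we restrict $\mathcal Z$ to $|x|\le\mu+2T\sigma$.

In part 1, the members of $\mathcal D_T$ are non-decreasing, and on $\mathcal Z$ they take values in an interval of length $B=2\mu+6T\sigma$. Hence $\log\mathcal N(t)\le CB/t$ \citep[Theorem~2.7.5]{VandervaartWellner1996}. The rule $d^*$ belongs to $\mathcal D$, because its derivative is a posterior variance divided by $\sigma^2$. Apply part 2 of Corollary~\ref{cor-entropy} with $p=1$.

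In part 2, $d_G(x,s)=\int te^{g(t)}dG(t)/\int e^{g(t)}dG(t)$, where $g(t)=(tx-t^2/2)/s^2$. On $\mathcal Z$, $g$ is a quadratic in $t/\mu$ whose coefficients have absolute sum at most $K=C'(\log n)^{1/2}$. The Taylor polynomial of the exponential of some degree $D\le C'\log n$ approximates $e^{g}$ within $n^{-3}$ on $[-\mu,\mu]$. It is a polynomial of degree $2D$ in $t/\mu$, whose coefficients have absolute sum at most $e^K$.

Suppose that the first $2D+1$ moments of $t/\mu$ under two priors agree within $n^{-3}$. Their numerators and denominators then agree within $C'e^Kn^{-3}$, and the denominators are at least $e^{-K}$. The two rules therefore differ by at most $C'e^{2K}n^{-3}\le C'/n$ on $\mathcal Z$. Partitioning the moment vectors into cells of side $n^{-3}$ gives $\log\mathcal N(C'/n)\le C'(\log n)^2$. Take $\alpha=\gamma=C'/n$ in \eqref{chaining}.
\end{proof}

\subsection{Proof of Theorem \ref{thrm-price}}

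For the upper bound, \eqref{finite} gives $\mathcal R_n(A)\le2A^2\log M$. With $T=2\ell^{1/2}$ we have $\Omega^2\le C\ell(\log\ell)^2$ and $e^{-T^2/4}\le\delta$, so Theorem~\ref{thrm-main} gives the claim when $\log M\le n$. When $\log M>n$, the estimator $X_i$ has regret at most $\sigma^2$.

The lower bound uses two lemmas. The first is a version of Assouad's method, stated in the notation of Section~\ref{section-general} so that it also applies to Theorem~\ref{thrm-general}. Let
\[
J=\min\{\lfloor\log_2M\rfloor,n\},\qquad N=\lfloor n/J\rfloor .
\]
Then $JN\ge n/2$ and $\delta/2\le1/N\le C\delta$.

\begin{lemma}
\label{lemma-assouad}
Consider a random pair of priors that takes finitely many values. Each prior is finitely supported or, in the Gaussian model with $\tau(\theta)=\theta$, has a finite second moment. If $EH^2\le1/(4N)$, then $\Psi(n,M)\ge E\Delta/32$.
\end{lemma}

\begin{proof}
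Form $J$ groups of $N$ indices. For each index $i$ in a group, draw an independent copy $(G_i^+,G_i^-)$ of the pair, and let $S_i$ record this pair and the group. For $\zeta\in\{+,-\}^J$, let $d_\zeta$ be the rule that uses $d_i^{\zeta_g}$ at each index $i$ of group $g$. At the leftover indices, fix the parameter and let every rule return the true value. This defines at most $M$ rules.

Fix the pairs. Draw $\zeta$ uniformly, and draw $\theta_i\sim G_i^{\zeta_g}$ independently for $i$ in group $g$. The worst-case regret of an estimator $\hat\tau$ is at least its average excess risk over $d_\zeta$. Since $d_\zeta(X_i,S_i)$ is the conditional mean of $\tau(\theta_i)$ given $\zeta$ and all the data, this excess equals
\[
\frac1n\sum_iE\{\hat\tau_i-d_\zeta(X_i,S_i)\}^2 .
\]
For $i$ in a group, condition on the signs and data of the other groups. With products taken over the group of $i$, the $i$th term is
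\begin{align*}
\frac12\sum_\pm\int(\hat\tau_i-d_i^\pm)^2\prod_lf_l^\pm
&\ge\frac14\int(d_i^+-d_i^-)^2\min(f_i^+,f_i^-)\int\min\Big(\prod_{l\ne i}f_l^+,\prod_{l\ne i}f_l^-\Big)\\
&\ge\frac{\Delta_i}8\prod_{l\ne i}(1-H_l^2)^2 .
\end{align*}
The last step uses Le Cam's inequality $\int\min(f,g)\ge\frac12\{\int(fg)^{1/2}\}^2$. This lower bound does not involve $\hat\tau$. Its mean over the random pairs is at least $\{1-1/(2N)\}^{N-1}E\Delta/8\ge E\Delta/16$. Since $JN\ge n/2$, some realization of the pairs forces regret at least $E\Delta/32$.
\end{proof}

\begin{lemma}
\label{lemma-pair}
Let $P_\theta=N(\theta,1)$. For every $N\ge1$ there are two priors with finite second moments such that $H^2\le1/(4N)$ and $\Delta\ge c\,\ell_N(\log\ell_N)^2/N$, where $\ell_N=e+\log N$.
\end{lemma}

\begin{proof}
Let $\gamma_v$ be the $N(0,v)$ density and let $b\ge2$ be an integer. We perturb the equal mixture of $N(2\pi b,1)$ and $N(-2\pi b,1)$. Its density $g_0$ and its marginal density $w=g_0*\gamma_1$ are
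\[
g_0(\theta)=e^{-2\pi^2b^2}\gamma_1(\theta)\cosh(2\pi b\theta),\qquad w(x)=e^{-\pi^2b^2}\gamma_2(x)\cosh(\pi bx).
\]
Define the complex polynomials
\[
P(z)=\prod_{j=1}^{b^2}\Big(1+\frac{\mathrm ibz}{j-1/2}\Big),\qquad\tilde P(\theta)=E\,P(2\theta+\mathrm i\sqrt2Z).
\]
We have $\gamma_1(\theta)\gamma_1(x-\theta)=\gamma_2(x)\gamma_{1/2}(\theta-x/2)$. Also $E(Z'+\mathrm iZ)^l=0$ for $l\ge1$ when $Z'$ is an independent copy of $Z$. Therefore
\begin{equation}
\label{deconvolution}
\{(\tilde P\gamma_1)*\gamma_1\}(x)=\gamma_2(x)\,E\,P(x+\sqrt2Z'+\mathrm i\sqrt2Z)=\gamma_2(x)P(x).
\end{equation}

We first bound $\tilde P$. For $y\ge0$, the product $\prod_{j\le m}(1+y/j)$ is the coefficient of $t^m$ in $(1-t)^{-y-1}$. Evaluating this series at $t=1/2$ shows that the product is at most $2^{m+y+1}$. Thus $|P(z)|\le2^{b^2+2b|z|+1}$, and
\[
|\tilde P(\theta)|\le2^{b^2+4b|\theta|+1}E\,2^{2\sqrt2\,b|Z|}\le4e^{3b^2}2^{4b|\theta|}\le8e^{3b^2}\cosh(2\pi b\theta).
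\]
So $\rho(\theta)=\tilde P(\theta)/\{8e^{3b^2}\cosh(2\pi b\theta)\}$ satisfies $|\rho|\le1$. By \eqref{deconvolution}, its posterior mean under $g_0$ is
\[
r(x)=\frac{\{(\rho g_0)*\gamma_1\}(x)}{w(x)}=\frac{e^{-(\pi^2+3)b^2}}8\cdot\frac{P(x)}{\cosh(\pi bx)} .
\]
It follows that
\[
|r(x)|^2w(x)=s_b\,\gamma_2(x)\frac{|P(x)|^2}{\cosh(\pi bx)},\qquad s_b=\frac{e^{-(3\pi^2+6)b^2}}{64}\ge e^{-40b^2}.
\]

Next we compare $r$ with its derivative. Euler's product for the hyperbolic cosine gives
\[
\frac{\cosh(\pi bx)}{|P(x)|^2}=\prod_{j>b^2}\Big\{1+\frac{b^2x^2}{(j-1/2)^2}\Big\}\in[1,e^{x^2}],
\]
because $\sum_{j>b^2}(j-1/2)^{-2}\le b^{-2}$. In particular $\int|r|^2w\le s_b$, and $\int_{-1}^1|r|^2w\ge s_b/(2e)$ since $\int_{-1}^1\gamma_2>1/2$. For $|x|\le1$,
\[
\operatorname{Im}\frac{r'(x)}{r(x)}=\sum_{j=1}^{b^2}\frac{b(j-1/2)}{(j-1/2)^2+b^2x^2}\ge\frac b2\sum_{j=b+1}^{b^2}\frac1{j-1/2}\ge\frac{b\log b}4 .
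\]
Hence $\int|r'|^2w\ge s_b(b\log b)^2/100$.

Either the real or the imaginary part of $r$ accounts for at least half of this integral. Take the corresponding part of $\rho$, subtract its mean under $g_0$, and call the result $\rho_1$. Let $r_1$ be its posterior mean. Centering does not change the derivative and does not increase the second moment, so
\[
|\rho_1|\le2,\qquad\int r_1^2w\le s_b,\qquad\int(r_1')^2w\ge\frac{s_b(b\log b)^2}{200}.
\]
For $0<t\le1/4$, the functions $g_0(1\pm t\rho_1)$ are probability densities, with marginals $f^\pm=w(1\pm tr_1)\ge w/2$. Tweedie's formula $d^\pm(x)=x+(\log f^\pm)'(x)$ gives $d^+-d^-=2tr_1'/(1-t^2r_1^2)$. Therefore
\[
H^2=1-\int w(1-t^2r_1^2)^{1/2}\le t^2s_b,\qquad\Delta\ge2t^2\int(r_1')^2w\ge\frac{t^2s_b(b\log b)^2}{100}.
\]

Finally, choose $b=\max\{2,\lfloor\{(\log N)/40\}^{1/2}\rfloor\}$ and $t^2=\min\{1/16,1/(4Ns_b)\}$. Then $s_b\ge e^{-160}/N$, so $c/N\le t^2s_b\le1/(4N)$. Since $(b\log b)^2\ge c\,\ell_N(\log\ell_N)^2$, the lemma follows.
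\end{proof}

By rescaling we may assume $\sigma=1$. Apply Lemma~\ref{lemma-assouad} to the non-random pair from Lemma~\ref{lemma-pair}. Since $1/N\asymp\delta$ and $\ell_N\asymp\ell$, this gives the lower bound in Theorem~\ref{thrm-price}. When $M=2$ there is a single group containing all indices, so the $S_i$ are all equal. \qed

\subsection{Proof of Theorem \ref{thrm-general}}

Lemma~\ref{lemma-assouad} and concavity give
\[
\Psi(n,M)\ge\frac{\omega\{1/(4N)\}}{32}\ge\frac{\omega(\delta/8)}{32}\ge\frac{\omega(\delta)}{256}.
\]

For the upper bound we may assume $\log M\le n$, since otherwise the estimator $0$ suffices. Fix the side information and rules $d_1,\dots,d_M$. We may assume that the rules take values in $[-1,1]$, because projecting them onto this interval lowers their risks.

Let $\nu$ be a probability measure that dominates the model. Let $\mathcal E$ be the set of estimators with values in $[-1,1]^n$ whose $i$th component depends only on $X_1,\dots,X_i$. This is a closed, bounded, convex subset of $L^2(\nu^n;\mathbb R^n)$, so it is weakly compact. For each pair $(\theta,j)$, the excess risk over $d_j$ at $\theta$ is convex on $\mathcal E$ and, by dominated convergence, continuous. It is therefore weakly lower semicontinuous.

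By compactness, it suffices to attain the bound simultaneously on an arbitrary finite set of pairs $(\theta,j)$. By the minimax theorem, it then suffices to attain it on average, when the pair $(\theta,K)$ is drawn from an arbitrary known distribution on that finite set.

Let $G_i$ be the conditional law of $\theta_i$ given $(X_1,\dots,X_{i-1},K)$, and let $\bar G_i$ be its conditional law given $(X_1,\dots,X_{i-1})$. Both are finitely supported. Let $f_i,\bar f_i$ be their marginal densities and $m_i,\bar m_i$ their posterior mean functions, and let $H_i^2$ and $\Delta_i$ refer to this pair. Given $\theta_i$, the observation $X_i$ is independent of $K$ and the earlier observations. Hence
\[
m_i(X_i)=E\{\tau(\theta_i)\mid X_1,\dots,X_i,K\},\qquad\bar m_i(X_i)=E\{\tau(\theta_i)\mid X_1,\dots,X_i\}.
\]
We use the estimator $\hat\tau_i=\bar m_i(X_i)$. The rule $d_K(X_i,S_i)$ cannot have smaller average risk than $m_i(X_i)$, so the average excess risk at index $i$ is at most
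\[
E\{m_i(X_i)-\bar m_i(X_i)\}^2=E\int(m_i-\bar m_i)^2f_i .
\]
Where $f_i\le2\bar f_i$ we have $f_i\le2\min(f_i,\bar f_i)$. Elsewhere $f_i\le12(f_i^{1/2}-\bar f_i^{1/2})^2$. Since $(m_i-\bar m_i)^2\le4$,
\[
\int(m_i-\bar m_i)^2f_i\le2\Delta_i+96H_i^2\le2\,\omega(H_i^2)+96H_i^2 .
\]
Now $2H_i^2$ is at most the Kullback--Leibler divergence $\mathrm{KL}(f_i\,\|\,\bar f_i)$, and the chain rule for mutual information gives
\[
\sum_{i=1}^nE\,\mathrm{KL}(f_i\,\|\,\bar f_i)=I(K;X_1,\dots,X_n)\le\log M .
\]
Thus $n^{-1}\sum_iEH_i^2\le\delta/2$. By Jensen's inequality, the average excess risk is at most $2\,\omega(\delta/2)+48\,\delta$, which completes the proof. \qed

\end{document}
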